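# Learning Deep Random ReLU Networks from Point Queries in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $f:\mathbb R^d\to\mathbb R$ is computed by a fully connected ReLU network with $L$ hidden layers, $N$ nodes and independent Gaussian weights, and that we may ask for the exact value of $f$ at points of our choice. We require only that $d$ and the widths exceed a fixed power of $L\log(N/\varepsilon)$. Under this condition we give

1. an algorithm which, for any input distribution of polynomially bounded scale, finds a network that *equals* $f$ outside a set of probability $\varepsilon$, in time polynomial in $N/\varepsilon$ with an exponent independent of the depth;

2. an algorithm which recovers $f$ on all of $\mathbb R^d$ in time $N^{O(L^2)}$, and a proof that the order $L^2$ of this exponent cannot be improved.

Both algorithms succeed with high probability. To our knowledge, polynomial time had been proved only for at most two hidden layers. The proofs combine gradient sampling by finite differences with restricted isometry estimates on unions of subspaces.

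**AMS subject classification (MSC 2020):** 68Q32, 68T07, 65D15, 60B20

## 1 Introduction

### 1.1 Learning a network from its values

Can a neural network be reconstructed efficiently by someone who may only evaluate it? In learning theory this is the problem of learning with membership queries, and in cryptography it is called model extraction. We call a class of networks *tractable* if reconstruction takes a number of queries and operations polynomial in the size of the network and the inverse of the error.

### 1.2 Intractability results

The class of all networks is not tractable. Under standard cryptographic assumptions, ReLU networks of a sufficiently large constant depth cannot be learned in polynomial time, even with queries and Gaussian inputs [6]. The general algorithms of [8, 12] take time exponential in the number of neurons.

It is therefore natural to ask about *most* networks, that is, networks with random weights. For constant depth, Daniely, Srebro and Vardi [11] approximate these from random examples in time $N^{\mathrm{poly}(1/\varepsilon)}$. This is polynomial only for fixed $\varepsilon$.

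### 1.3 One or two hidden layers

Fornasier, Schnass and Vybíral [14] learn functions $g(Ax)$ from point values. Their key observation is that finite differences are linear measurements of the gradient, and that every gradient lies in the span of the rows of $A$. A few compressed measurements and linear algebra then reveal the hidden directions, and the function is fitted afterwards.

For ReLU networks with one hidden layer, polynomial-time query algorithms are known for linearly independent weights [19] and, under Gaussian inputs, for arbitrary weights [7]. See [18] for other activations. Daniely and Granot [10] reached two hidden layers under general position assumptions. Their result covers most networks whose first layer is narrower than both the input and the second layer.

### 1.4 Deep networks

For greater depth there are methods that work well in experiments [4, 5, 13, 20]. Those for ReLU networks locate points where a neuron switches on, and read off its weights from the jump of the gradient. Their running time estimates rest on unproved assumptions about the network. A proof has to overcome four difficulties.

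- A jump does not say which neuron, or which layer, caused it.
- One jump gives at most $d+1$ numbers, while a neuron may have many more weights.
- A jump does not show on which side the neuron is active.
- Many deep neurons almost never switch. In the setting of [17] this was observed to make the cost grow exponentially with the depth.

We prove that random networks are tractable at every depth up to a fixed power of the smallest layer size (Theorem 4.1). The layers may expand and contract in any way. We also determine the cost of recovering the function everywhere (Theorem 4.4).

We apply the idea of [14] locally. Near a switching point, $f$ is an affine function plus one ridge function, so the difference of two gradients lies in the span of a single hidden vector. We compress these vectors to a few coordinates. Our main geometric result is that, in a ball of the corresponding low-dimensional slice, the switching surfaces of *all* neurons of *all* layers are nearly flat, are nearly orthogonal, and cross one another. A compressed gradient therefore identifies its neuron and tells us how to switch it.

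Several ingredients are due to others. Gradient jumps and the bending of switching surfaces are used in [5, 19, 20]. Unknown signs are absorbed into a linear term in [7], and neurons that are always active are treated as linear in [17]. Local linearity of random networks is studied in [1, 2], and the counting of subspaces in Section 4 follows [3, 15].

Section 2 sets up the model. Section 3 gives an algorithm for all networks that satisfy a deterministic flatness condition. Section 4 verifies this condition for random networks and proves the main theorems. Section 5 discusses their scope.

### 1.5 Notations

We write $t^+=\max(t,0)$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. For a subspace $V$, the orthogonal projection onto $V$ is $\pi_V$, and $\mathbb B_V(y,r)=\{y+t:t\in V,\ |t|\le r\}$. The letters $c,C$ denote positive absolute constants that may change from line to line. Queries are answered exactly. Arithmetic on real numbers and the drawing of a Gaussian number have unit cost.

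## 2 The Model and Its Simplifications

A network has hidden layers of widths $n_1,\dots,n_L$, and we put $N=d+n_1+\dots+n_L$. A neuron $v$ of layer $\ell$ has the pre-activation
$$z_v(x)=\langle w_v,\varphi_{\ell-1}(x)\rangle+b_v,\qquad\text{where }\ \varphi_0(x)=x,\quad \varphi_\ell=(z_v^+)_{v\text{ in layer }\ell}.$$
The output is $f=\langle o,\varphi_L\rangle+o_0$.

In a *random network* all parameters are independent, and

- $w_v\sim\mathcal N(0,I/d)$ in layer 1 and $w_v\sim\mathcal N(0,2I/n_{\ell-1})$ in layer $\ell\ge2$;
- $b_v\sim\mathcal N(0,\sigma^2)$, where $0\le\sigma\le1$;
- each entry of $o$ has a density.

For $\sigma=0$ the hidden layers follow the standard initialization [16], up to a scaling of the input. The learner knows $d,N,L$ and $\sigma$.

The *pattern* $P(x)$ is the set of neurons that are *active* at $x$, meaning $z_v(x)>0$. Given a set $P$ of neurons, replace $z_u^+$ by $z_u$ for $u\in P$ and by $0$ otherwise. This turns $z_v$ and $f$ into affine functions $z_v^P$ and $f^P$. We abbreviate $z_v^{P(x)}$ and $f^{P(x)}$ by $z_v^x$ and $f^x$.

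By induction on the layers, $P(x)=P$ holds exactly when $z_v^P(x)>0$ for $v\in P$ and $z_v^P(x)\le0$ for $v\notin P$. So the points with a given pattern form a convex set, and increments of $z_v$ along a segment are obtained by integrating $\nabla z_v^x$. A point is *regular* if no $z_v$ vanishes there.

**Lemma 2.1.** *Let $P$ and $P'$ differ only in the neuron $u$. For every $v$, the function $z_v^P-z_v^{P'}$ is a multiple of $z_u^P$, and it is zero unless $v$ lies in a higher layer than $u$. Moreover,*
$$f^P-f^{P'}=\pm\, c(u,P)\,z_u^P, \tag{1}$$
*where $c(u,P)$ is the sum, over all paths from $u$ to the output through neurons of $P$, of the product of the weights on the path.*

*Proof.* The output of $u$ changes by $\pm z_u^P$. The higher layers act by the same affine maps for $P$ and $P'$. ∎

We call the network *generic* if $c(u,P)\neq0$ whenever $P$ meets every layer. These are finitely many nonzero polynomials in the weights, so a random network is almost surely generic.

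Two simplifications remove the last two difficulties of Section 1.4. First, we freeze the neurons that we never see switch. Fix a base point $x_0$ and a set $U$ of neurons. For each $u\notin U$, replace $z_u^+$ by $z_u$ if $u$ is active at $x_0$, and by $0$ otherwise. Denote the resulting pre-activations by $\tilde z_v$ and the output by $f_U$. By induction on the layers,
$$\tilde z_v=z_v\ \text{ and }\ f_U=f\quad\text{on}\quad\Omega_U=\{x:P(x)\setminus U=P(x_0)\setminus U\}. \tag{2}$$

Second, we write $t^+=(t+|t|)/2$. For $R\subset U$ let $\mathcal L(R)$ be the span of the affine functions and the functions $|\tilde z_u|$, $u\in R$. Another induction gives
$$f_U\in\mathcal L(U),\qquad \tilde z_v\in\mathcal L(\{u\in U:u\text{ lies in a lower layer than }v\}). \tag{3}$$
These spaces do not change when $\tilde z_u$ is multiplied by a nonzero number, so signs need not be determined.

Near a regular point $x\in\Omega_U$, each $\psi\in\mathcal L(U)$ agrees with an affine function, which we call $\psi^x$. For $\psi=\tilde z_v$ it is $z_v^x$.

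**Lemma 2.2.** *Let $R\subset U$, and let $X$ be a nonempty set of regular points of $\Omega_U$. Assume that for each $u\in R$ there are two points of $X$ whose patterns differ exactly in $u$. If $\chi\in\mathcal L(R)$ and $\chi^x=0$ for all $x\in X$, then $\chi=0$.*

*Proof.* Write $\chi$ as an affine function plus $\sum_{u\in R}\beta_u|\tilde z_u|$. Suppose that some $\beta_u$ is nonzero, and take such a $u$ in the highest possible layer. Let $x,x'$ be the corresponding points. By Lemma 2.1, all other terms give the same affine function at $x$ and at $x'$. Hence $0=\chi^x-\chi^{x'}=\pm2\beta_uz_u^x$, which contradicts $z_u(x)\ne0$. So $\chi$ is affine, and it vanishes near a point. ∎

We now state the geometric condition. Fix $k\le d$, let $E$ be the span of the first $k$ coordinate vectors, and define the *compressed gradients*
$$a_v(x)=\pi_E\nabla z_v^x .$$

**Definition 2.3.** Let $\kappa=1/100$ and let $V\supset E$ be a subspace. The network is *$(r,V)$-flat at $y$* if, for all neurons $u,v$:

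- (F1) $|z_v(y)|\le r$;
- (F2) $|\langle a_u(y),a_v(y)\rangle-\mathbf 1_{u=v}|\le\kappa$;
- (F3) for every $x\in\mathbb B_V(y,12r)$ we have $|a_v(x)-a_v(y)|\le\kappa$ and $|\pi_V\nabla z_v^x|\le2$, and $P(x)$ meets every layer.

In particular every $z_v$ is $2$-Lipschitz on this ball.

## 3 The Case of Flat Networks

In this section the network is fixed. We are given points $x_0,\dots,x_m$ with $m\ge1$, and an integer $M\ge\max(N,m)$. For $1\le i\le m$ and $0\le j\le M^2$ put
$$V_i=E+\operatorname{span}(x_i-x_0),\qquad y_{ij}=x_0+jM^{-2}(x_i-x_0).$$
We are also given radii $r(y_{ij})\in[1/M,M]$. We assume:

- (A1) the network is generic, and all entries of all $w_v$ are at most $M$ in absolute value;
- (A2) $|x_i-x_0|\le M$, and the network is $(r(y_{ij}),V_i)$-flat at $y_{ij}$, for all $i,j$;
- (A3) $|z_v(x_i)|>3/M$ for all $v$ and all $0\le i\le m$.

### 3.1 The Algorithm

Put $K_1=M^{23}$, $K_2=M^{40}$ and $h=M^{-73-2L}$. To *scan* a segment, divide it into $2K_2$ equal steps. At each division point $x$, form the affine function with value $f(x)$ at $x$ and slopes
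$$\frac{f(x+he_j)-f(x)}{h},\qquad j=1,\dots,d. \tag{4}$$
A step from $x$ to $x'$ is a *kink* if the two affine functions differ. Its *position* is $x$, its *jump* $G$ is their difference, and its *normal* is $\pi_E\nabla G/|\pi_E\nabla G|$.

By (1) and flatness, we expect a normal to be close to $\pm a_v$ for the neuron $v$ that switched. We therefore say that two unit vectors *match* if $|\langle a,a'\rangle|>1/2$. To *add* a vector to a list means to append it unless it matches a member.

Scanning along a normal makes the same neuron switch again. This lets us carry each neuron that we meet back to $x_0$, refreshing its normal on the way. There we follow its switching surface across those of the other neurons, which yields enough linear equations to determine it.

Write $I(x,a,r)$ for the segment from $x-5ra$ to $x+5ra$. A *shift* is a centered Gaussian vector in $E$ with covariance $M^{-8}I$.

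> **Algorithm 1.**
>
> 1. Draw a shift $\tau_0$. For each $i$, start with an empty list and do the following for $j=M^2,\dots,1$.
>    - Draw a fresh shift $\tau$ and scan $I(y_{ij}+\tau,a,r(y_{ij}))$ for each $a$ in the list.
>    - Scan the segment from $y_{ij}+\tau_0$ to $y_{i,j-1}+\tau_0$.
>    - Empty the list, and add to it the normals of the kinks just found.
>
>    Add the members of the $m$ final lists to a common list $\mathcal A$.
>
> 2. Put $r=r(x_0)$ and draw a fresh shift $\tau$. For each $a\in\mathcal A$ scan the *spine* $I(x_0+\tau,a,r)$. For each ordered pair $a\neq a'$ in $\mathcal A$ scan the *teeth*
> $$I\big(x_0+\tau+5r(i/K_1)a',\,a,\,r\big),\qquad i=-K_1,\dots,K_1 .$$
> Add all normals found to $\mathcal A$. If $\mathcal A$ has grown, repeat this step. Otherwise let $\mathcal K(a)$ be the set of kinks of this round that lie on a segment of direction $a$ and whose normal matches $a$.
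>
> 3. Let $\mathcal L$ be the space of affine functions. While $\mathcal A$ has unmarked members, find an unmarked $a$ for which the linear system
> $$\psi\in\mathcal L,\qquad \psi^\xi=\lambda_\xi G\ \text{ for each kink of }\mathcal K(a)\text{ with position }\xi\text{ and jump }G \tag{5}$$
> has a solution $(\psi,\lambda)$ with $\lambda_\xi=1$ at the kink on the spine. Mark $a$ and adjoin $|\psi|$ to $\mathcal L$.
>
> 4. Return $\hat f\in\mathcal L$ such that $\hat f^x$ is the function measured by (4), for $x=x_0$ and for all division points $x$ of the last spines.

The space $\mathcal L$ is stored as a list of generators, each new one being the absolute value of a linear combination of earlier ones. Thus $\hat f$ is a network with skip connections and at most $N$ absolute value gates, and it can be rewritten as a ReLU network of polynomial size. The algorithm aborts if an instruction cannot be carried out or a list reaches length $N$.

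**Theorem 3.1.** *Assume (A1)–(A3) and $M\ge C$. Algorithm 1 uses at most $M^C$ queries and operations. With probability at least $1-1/M$ it returns $\hat f=f_U$, where $U$ contains every neuron that is active at some but not all of $x_0,\dots,x_m$.*

### 3.2 The Analysis

In the next two lemmas the network is $(r,V)$-flat at $y$, and $\mathbb B=\mathbb B_V(y,12r)$. A unit vector $a\in E$ *points to $v$ at $y$* if it lies within $4\kappa$ of $a_v(y)$ or of $-a_v(y)$.

**Lemma 3.2.**

*(i) For $x\in\mathbb B$, the vector $a_v(x)/|a_v(x)|$ lies within $3\kappa$ of $a_v(y)$.*

*(ii) Let $a$ point to $v$. On $\mathbb B$, the function $\langle a_v(x),a\rangle$ has constant sign and absolute value at least $0.95$, while $|\langle a_u(x),a\rangle|\le0.07$ for $u\ne v$.*

*(iii) If $a$ points to $v$ and $a'$ points to $u$, they match exactly when $u=v$.*

*(iv) Let $a$ point to $v$, let $\tau\in E$ with $|\tau|\le r$, and let $x=y+\tau$ or $x=y+\tau+\beta a'$, where $|\beta|\le5r$ and $a'$ points to another neuron. Then $z_v$ is strictly monotone on $I(x,a,r)$ and has opposite signs at its ends. These signs do not depend on $x$.*

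*Proof.* By (F2) and (F3), $|a_v(x)|$ is within $2\kappa$ of $1$, which gives (i). For (ii) we may assume $|a-a_v(y)|\le4\kappa$. Then $|a_v(x)-a|\le5\kappa$, so $\langle a_v(x),a\rangle\ge0.95$. Also $|\langle a_u(y),a\rangle|\le\kappa+4\kappa(1+\kappa)\le6\kappa$, and passing from $y$ to $x$ adds at most $\kappa$.

In (iii), if $u=v$ then $a'$ is within $8\kappa$ of $\pm a$. Otherwise $|\langle a,a'\rangle|\le10\kappa$.

In (iv) the segment lies in $\mathbb B$, and $|z_v(x)|\le r+2r+0.07\cdot5r=3.35r$. By (ii), $z_v$ changes by at least $4.75r$ on each half of the segment, in a direction independent of $x$. ∎

The shifts keep the scans away from places where several neurons switch together.

**Lemma 3.3.** *Let $t\in V$ with $|t|\le10r$, let $u_1,\dots,u_j$ be $j\le3$ distinct neurons, and let $\tau$ be a shift. For every $\mu>0$,*
$$\mathbb P\big\{|\tau|\le r\ \text{ and }\ |z_{u_l}(y+t+\tau)|\le\mu\text{ for all }l\big\}\le(3\mu M^4)^j .$$

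*Proof.* The Gram matrix of the vectors $a_{u_l}(y)$ has eigenvalues at least $1-3\kappa$, so their span $W$ has dimension $j$. Condition on the component of $\tau$ orthogonal to $W$. Let two values of $\tau$ in the event differ by $w\in W$. By (F3), the vectors $(z_{u_l})_l$ at the two points differ in norm by at least
$$(\sqrt{1-3\kappa}-\sqrt3\,\kappa)|w|\ge|w|/2 .$$
They also differ by at most $2\sqrt3\,\mu$, so $|w|\le7\mu$. Hence $\pi_W\tau$ is confined to a cube of side $7\mu$. Its density is at most $(M^4/\sqrt{2\pi})^j$. ∎

Put $h_1=5M/K_1$ and $h_2=5M/K_2$. These bound the spacing of the teeth and the length of a step. The *coarse points* of a round of Step 2 are the points
$$x_0+\tau+5r(i'a+ia')/K_1,\qquad a\neq a'\in\mathcal A,\quad |i|,|i'|\le K_1 .$$

**Corollary 3.4.** *With probability at least $1-1/M$, all of the following hold.*

- *(S0) Every shift has norm at most $1/M$.*
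- *(S1) At each division point, all neurons have $|z_v|>M^{-73}$.*
- *(S2) At each division point, at most one neuron has $|z_v|\le2h_2$.*
- *(S3) At each coarse point, at most two neurons have $|z_v|\le8h_1$.*

*Proof.* There are at most $3M^3$ shifts, each with $\mathbb E|\tau|^2\le M^{-7}$. So (S0) fails with probability at most $3M^{-2}$.

Every point in question has the form $y_{ij}+t+\tau$, where $t\in V_i$ satisfies $|t|\le10r(y_{ij})$ and is determined before $\tau$ is drawn. There are at most $CM^3K_1K_2=CM^{66}$ division points and $CM^3K_1^2=CM^{49}$ coarse points. By Lemma 3.3, the probabilities that (S0) holds while (S1), (S2) or (S3) fails are at most
$$CM^{66}\cdot M\cdot M^{-69},\qquad CM^{66}\cdot M^2\cdot M^{-70},\qquad CM^{49}\cdot M^3\cdot M^{-54},$$
respectively. The total is $CM^{-2}\le1/M$. ∎

From now on we assume (S0)–(S3).

**Lemma 3.5.** *At $x_0$ and at every division point $x$, formula (4) yields $f^x$. In each step at most one neuron switches. A step is a kink exactly when some neuron $v$ switches, and the jump is then a nonzero multiple of $z_v^x$.*

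*Proof.* By (A1), all partial derivatives of all $z_v^P$ are at most $N^{L-1}M^L\le M^{2L}$ in absolute value. So (S1), or (A3) at $x_0$, gives $P(x+he_j)=P(x)$. This proves the first claim. A neuron that switches in a step starting at $x$ has $|z_v(x)|\le2h_2$, so (S2) gives the second. The third follows from (1), because the network is generic and $P(x)$ meets every layer. ∎

**Lemma 3.6.** *Step 2 ends after at most $N$ rounds. The members of $\mathcal A$ then point at $x_0$ to distinct neurons. The set $U$ of these neurons has the property stated in Theorem 3.1, and all division points of the last round lie in $\Omega_U$.*

*Proof.* Consider stage $(i,j)$ of Step 1. By Lemmas 3.5 and 3.2(i), each normal found is within $3\kappa$ of $\pm a_v(y_{ij})$, where $v$ is the neuron that switched. Since $|y_{ij}-y_{i,j-1}|\le1/M$, condition (F3) shows that the normal points to $v$ at $y_{i,j-1}$. By Lemma 3.2(iii), the new list has exactly one vector for each neuron that switched. By Lemma 3.2(iv), each of these neurons switches again at the next stage. So a neuron never leaves the list.

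By (A3) and (S0), a shift does not change the pattern at any $x_i$. A neuron that is active at exactly one of $x_0$ and $x_i$ therefore switches between $x_i+\tau_0$ and $x_0+\tau_0$, and enters the list.

In Step 2 all normals point at $x_0$ to the neurons that produced them. Every round but the last adds a neuron, and there are fewer than $N$ neurons. In the last round only neurons of $U$ switch. The midpoint of each tooth is a division point of a spine, since $K_1$ divides $K_2$, and each spine has midpoint $x_0+\tau$. So every division point is joined by steps to $x_0+\tau$, whose pattern is $P(x_0)$. ∎

It remains to show that (5) has no false solutions. The jumps are known only up to unknown factors, and the teeth tie these factors together.

**Lemma 3.7.** *Let $a\in\mathcal A$ point to $v$. If $\psi\in\mathcal L(U\setminus\{v\})$ satisfies the equations in (5), with $\lambda_\xi=1$ on the spine, then $\psi$ is a nonzero multiple of $\tilde z_v$.*

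*Proof.* By Lemma 3.2, each segment of direction $a$ carries exactly one kink of $\mathcal K(a)$, namely the step in which $v$ switches. By Lemma 3.5 the equations say that $\psi^\xi=\mu_\xi z_v^\xi$ for some numbers $\mu_\xi$. The number $\mu$ belonging to the spine is nonzero.

Let $a'\in\mathcal A$ point to $u\neq v$, and let $\xi_i$ be the position of the kink on the $i$-th tooth of the pair $(a,a')$. The tooth with $i=0$ is the spine. The sign of $z_v(\xi_i)$ is the same for all $i$. By Lemma 3.2(ii), the parameters of the zeros of $z_v$ on adjacent teeth differ by at most $(0.07/0.95)h_1$. Hence $|\xi_{i+1}-\xi_i|\le3h_1$.

We claim that $P(\xi_i)$ and $P(\xi_{i+1})$ differ in at most one neuron. Otherwise two neurons, and also $v$, would have pre-activations of absolute value at most $6h_1$ at $\xi_i$. There is a coarse point within $h_1$ of $\xi_i$, so this contradicts (S3).

If the two patterns agree, then $\mu_{\xi_i}=\mu_{\xi_{i+1}}$. Suppose that they differ in the neuron $w\ne v$. By Lemma 2.1, both $\psi^{\xi_i}-\psi^{\xi_{i+1}}$ and $z_v^{\xi_i}-z_v^{\xi_{i+1}}$ are multiples of $z_w^{\xi_i}$. Therefore
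$$(\mu_{\xi_i}-\mu_{\xi_{i+1}})\,z_v^{\xi_i}\in\mathbb R\, z_w^{\xi_i}.$$
By (F2) and (F3), $a_v(\xi_i)$ and $a_w(\xi_i)$ are linearly independent, so again $\mu_{\xi_i}=\mu_{\xi_{i+1}}$. It follows that $\mu_\xi=\mu$ throughout $\mathcal K(a)$.

Apply Lemma 3.2(iv) with the roles of $a$ and $a'$ exchanged. It shows that $z_u$ has opposite signs at $\xi_{-K_1}$ and $\xi_{K_1}$. So for some $i$ the patterns at $\xi_i$ and $\xi_{i+1}$ differ exactly in $u$. This holds for every $u\in U\setminus\{v\}$. By (3), we may apply Lemma 2.2 to $\chi=\psi-\mu\tilde z_v$, and we obtain $\chi=0$. ∎

**Proof of Theorem 3.1.** We show by induction that $\mathcal L=\mathcal L(R)$ throughout Step 3, where $R$ is the set of neurons whose vectors are marked. Suppose that $R\neq U$, and take $v\in U\setminus R$ in the lowest possible layer. By (3) we have $\tilde z_v\in\mathcal L(R)$, and a multiple of it solves the corresponding system. So some system is solvable. Whichever solvable system is chosen, Lemma 3.7 shows that its solution is a nonzero multiple of the correct $\tilde z$. This completes the induction, and at the end $\mathcal L=\mathcal L(U)$.

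By (2) and (3), $f_U$ solves the system of Step 4. Each $u\in U$ switches alone in some step of its spine, so Lemma 2.2 gives $\hat f=f_U$.

There are at most $CM^{66}$ division points, each costing $d+1$ queries. The affine functions $\psi^x$ of the generators are computed recursively, and Steps 3 and 4 solve at most $N^2$ linear systems of polynomial size. ∎

## 4 The Case of Random Networks

### 4.1 The Algorithm

The natural scale of a point is
$$s(x)=\big(|x|^2/d+\sigma^2\big)^{1/2},$$
the standard deviation of a pre-activation in the first layer. We shall see that a random network is flat at any given point, with a radius proportional to this scale. It remains to choose the parameters. The constant $C_1$ below comes from Proposition 4.2.

> **Algorithm 2.** The input consists of $\delta$, $B\ge1$ and points $x_1,\dots,x_m$ with $1/B\le s(x_i)\le B$.
>
> - Put $M=\lceil100NmB/\delta\rceil$, $\Lambda=5\log M$ and $k=\lceil C_1(L\Lambda)^{10}\rceil$.
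> - Draw $x_0$ uniformly from the sphere of radius $B\sqrt d$.
> - Change coordinates by $x\mapsto\sqrt{k/d}\,x$, each point keeping its scale $s$.
> - Run Algorithm 1 with $r(y)=5s(y)\sqrt{L\Lambda}$, and return its output in the original coordinates.

**Theorem 4.1.** *Let $0<\varepsilon,\delta<1/2$ and $B\ge1$. Let $\mathcal D$ be any distribution on $\{x:1/B\le s(x)\le B\}$, fixed before the random network is drawn. Assume that*
$$\min(d,n_1,\dots,n_L)\ge C\Big(L\log\frac{NB}{\varepsilon\delta}\Big)^{14}.$$
*Apply Algorithm 2 to $m=\lceil(N/\varepsilon)\log(2N/\delta)\rceil$ independent samples from $\mathcal D$. It uses at most $(NB/(\varepsilon\delta))^C$ queries and operations. With probability at least $1-\delta$ over the network, the samples and the algorithm,*
$$\mathcal D\{x:\hat f(x)\ne f(x)\}\le\varepsilon .$$

**Remark 1.** (i) The error counts every point at which $\hat f$ and $f$ differ, however slightly. The theorem therefore does not exploit the fact that a deep random network varies little on a sphere.

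(ii) For $\sigma=0$, patterns are invariant under positive scaling. After normalizing the samples we may take $B=1$, and the theorem holds for every distribution on $\mathbb R^d\setminus\{0\}$.

### 4.2 The Analysis

We use the following standard facts; see [21] for background.

- (T1) *Bernstein's inequality.* An average of $n$ independent copies of a variable with subexponential norm at most $C$ deviates from its mean by more than $\eta\le1$ with probability at most $2e^{-c\eta^2n}$.
- (T2) *Gaussian concentration.* For a standard Gaussian vector $g$ and a matrix $A$ of rank at most $j$, we have $|Ag|\le\|A\|(\sqrt j+t)$ with probability at least $1-e^{-t^2/2}$. With the same probability, a standard Gaussian $i\times j$ matrix has norm at most $\sqrt i+\sqrt j+t$.
- (T3) *Nets.* The unit sphere of $\mathbb R^j$ has an $\eta$-net of size at most $(3/\eta)^j$. The norm of a quadratic form is at most twice its largest absolute value on a $1/4$-net.
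- (T4) *Pattern counting.* For $n$ affine functions of $j$ variables, the set of those that are positive at a point takes at most $(n+1)^j$ values.

In this subsection we work in the new coordinates of Algorithm 2. Thus $w_v\sim\mathcal N(0,I/k)$ in layer 1, and $s(x)^2=|x|^2/k+\sigma^2$.

**Proposition 4.2.** *There are absolute constants $C_1,C_2$ with the following property. Let $\Lambda\ge\log N$, $k=\lceil C_1(L\Lambda)^{10}\rceil$ and $\min(d,n_1,\dots,n_L)\ge C_2(L\Lambda)^{14}$. Fix $y$ with $s(y)>0$, and a subspace $V\supset E$ of dimension at most $k+1$. With probability at least $1-e^{-\Lambda}$, the network is $(5s(y)\sqrt{L\Lambda},V)$-flat at $y$. Moreover, for $\mu>0$,*
$$\mathbb P\{\min_v|z_v(y)|\le\mu\}\le e^{-\Lambda}+2N\mu/s(y). \tag{6}$$

*Proof.* Dividing $y$ and the biases by $s(y)$, we may assume $s(y)=1$; the new $\sigma$ is still at most $1$. Put
$$r=5\sqrt{L\Lambda},\qquad T=kL\Lambda,\qquad\eta=\frac{\kappa}{10L},\qquad\theta=\frac{c_0}{(L\Lambda)^3}.$$
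We choose first $c_0$ small, then $C_1$ large, and then $C_2$ large. This ensures
$$k\theta^3\ge CL\Lambda,\qquad \theta n_\ell\ge CT,\qquad\eta^2n_\ell\ge CT. \tag{7}$$

*Normalization.* Let $H_0(x)=x/\sqrt k$ and $H_\ell=\sqrt{2/n_\ell}\,\varphi_\ell$. In layer $\ell$ we then have $z_v=\langle g_v,H_{\ell-1}\rangle+b_v$, where the $g_v$ are the rows of a standard Gaussian matrix $G_\ell$. Let $D_\ell^x$ be the diagonal $0/1$ matrix of the neurons of layer $\ell$ that are active at $x$. Let $J_0^x$ be the inclusion of $V$ in $\mathbb R^d$, and put
$$J_\ell^x=\sqrt{2/n_\ell}\;D_\ell^xG_\ell J_{\ell-1}^x .$$
For $v$ in layer $\ell$, the chain rule gives
$$\pi_V\nabla z_v^x=k^{-1/2}(J_{\ell-1}^x)^{\mathsf T}g_v. \tag{8}$$

*Events for one layer.* Condition on the layers below $\ell$, and write $n=n_\ell$ and $G=G_\ell$. The $z_v(y)$ of layer $\ell$ are independent centered Gaussians of variance $q_\ell=|H_{\ell-1}(y)|^2+\sigma^2$.

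By (T4), applied layer by layer, the lower layers have at most $N^{(k+1)L}\le e^{2T}$ patterns on $y+V$. So the set
$$\mathcal S=\bigcup_{x\in y+V}\big(\operatorname{range}J_{\ell-1}^x+\operatorname{range}J_{\ell-1}^y\big)$$
is a union of at most $e^{2T}$ subspaces of dimension at most $4k$. Consider the following events.

- (a) For all $p\in\mathcal S$, we have $\big|\tfrac2n|D_\ell^yGp|^2-|p|^2\big|\le\eta|p|^2$ and $|Gp|^2\le2n|p|^2$.
- (b) For all $p\in\mathcal S$ and all sets $F$ of at most $\theta n$ neurons, $\sum_{u\in F}\langle g_u,p\rangle^2\le Cn\theta\log(1/\theta)|p|^2$.
- (c) We have $\big||H_\ell(y)|^2-q_\ell\big|\le\eta q_\ell$, and at least $n/4$ neurons are active at $y$. At most $\theta n/2$ neurons have $|z_u(y)|\le\theta\sqrt{q_\ell}/4$, and all have $|z_u(y)|\le3\sqrt{q_\ell\Lambda}$.
- (d) For all $v$ in the layer and all $x\in y+V$, we have $|(J_{\ell-1}^x-J_{\ell-1}^y)^{\mathsf T}g_v|\le C\sqrt T\,\|J_{\ell-1}^x-J_{\ell-1}^y\|$.
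- (e) For all $v$ in the layer, $|\pi_V\nabla z_v^y|\le3/2$, and (F2) holds for all $u$ in layers $1,\dots,\ell$.

Assume that these events hold in all lower layers. Since $q_1=1$, event (c) gives $1/2\le q_\ell\le2L$. By (a), the squared singular values of $J_{\ell-1}^y$ lie between $(1-\eta)^L$ and $(1+\eta)^L$, hence within $\kappa/5$ of $1$. We claim that each event then fails in layer $\ell$ with probability at most $Ce^{-3\Lambda}$.

For (a), fix a unit vector $p$. The variables $2\cdot\mathbf 1_{z_u(y)>0}\langle g_u,p\rangle^2$ have mean $1$, by the symmetry $(g_u,b_u)\mapsto(-g_u,-b_u)$. Apply (T1) to them and to $\langle g_u,p\rangle^2$. Then take a union bound over $1/4$-nets of the subspaces, using (T3) and (7).

For (b), there are at most $(e/\theta)^{\theta n}$ sets $F$. Apply (T2) to each set and each subspace, with $t^2=C\theta n\log(1/\theta)$. Event (c) follows from (T1), the Chernoff bound for binomial variables and the Gaussian tail bound. For (d), apply (T2) with $t=4\sqrt T$ to each of the at most $Ne^{2T}$ pairs of a neuron and a matrix.

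For (e), the vector (8) at $x=y$ is Gaussian, with covariance between $(1-\kappa/5)I/k$ and $(1+\kappa/5)I/k$ on $V$. So its norm is at most $3/2$, and $|a_v(y)|^2$ is within $\kappa$ of $1$, except with probability $Ce^{-ck}$. For $u\neq v$ in layers $1,\dots,\ell$, the vector $a_u(y)$ does not depend on $g_v$. Given $a_u(y)$, the product $\langle a_u(y),a_v(y)\rangle$ is a centered Gaussian of variance at most $2|a_u(y)|^2/k$. Hence (e) fails with probability at most $CN^2e^{-ck}$.

This proves the claim. As $L\le N\le e^\Lambda$ and $N\ge C_2$, all events hold in all layers with probability at least $1-e^{-\Lambda}$. The bound $q_\ell\ge1/2$ on the conditional variances also gives (6).

*Flatness.* Assume that all events hold. Then (F1) follows from (c), and (F2) from (e). For (F3) let $\mathbb B=\mathbb B_V(y,12r)$ and
$$\Delta_\ell=\max_{x\in\mathbb B}\|J_\ell^x-J_\ell^y\|,\qquad \Delta_0=0 .$$
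Suppose that $\Delta_{\ell-1}\le1/2$, so that $\|J_{\ell-1}^x\|\le2$ on $\mathbb B$. Integrate (8) from $y$ to $x\in\mathbb B$ and use (a). This gives
$$\sum_{u\text{ in layer }\ell}(z_u(x)-z_u(y))^2\le\frac{8n(12r)^2}{k}\le\frac{CnL\Lambda}{k}.$$
A neuron that is active at exactly one of $x$ and $y$ satisfies $|z_u(y)|\le\theta\sqrt{q_\ell}/4$ or $|z_u(x)-z_u(y)|\ge\theta/8$. By (c) and (7), the number of such neurons is at most
$$\frac{\theta n}2+\frac{CnL\Lambda}{k\theta^2}\le\theta n .$$
Since $\theta<1/4$, layer $\ell$ has an active neuron at $x$. Next,
$$J_\ell^x-J_\ell^y=\sqrt{2/n}\,\Big[D_\ell^yG\,(J_{\ell-1}^x-J_{\ell-1}^y)+(D_\ell^x-D_\ell^y)\,GJ_{\ell-1}^x\Big].$$
Bounding the first term by (a) and the second by (b), we find
$$\Delta_\ell\le(1+\eta)\Delta_{\ell-1}+C\sqrt{\theta\log(1/\theta)}.$$
As $(1+\eta)^L\le2$, this yields $\Delta_\ell\le CL\sqrt{\theta\log(1/\theta)}$. We have $\log(1/\theta)\le\log(1/c_0)+6\Lambda$, and therefore
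$$\sqrt{L\Lambda}\;\Delta_\ell\le C\sqrt{c_0\log(1/c_0)} .$$
The constant $C$ here does not depend on $c_0$. For small $c_0$ we get $\Delta_\ell\le1/2$, so the induction continues. Finally, (8) and (d) give
$$|\pi_V\nabla z_v^x-\pi_V\nabla z_v^y|\le C\sqrt{L\Lambda}\;\Delta_{\ell-1}\le\kappa$$
for $v$ in layer $\ell$. Together with (e), this proves (F3). ∎

**Corollary 4.3.** *Let the input points of Algorithm 2 be independent of the network, and let $\min(d,n_1,\dots,n_L)\ge C(L\log(NmB/\delta))^{14}$. The algorithm uses at most $(NmB/\delta)^C$ queries and operations. With probability at least $1-\delta/2$ it returns $f_U$, where $U$ contains every neuron that is active at some but not all of $x_0,\dots,x_m$.*

*Proof.* We check the hypotheses of Theorem 3.1. By the usual bound for spherical caps, $\langle x_0,x_i\rangle\ge-|x_0||x_i|/2$ for all $i$, except with probability $me^{-d/8}\le1/M$. For $y=(1-t)x_0+tx_i$ with $0\le t\le1$, this implies
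$$|y|\ge\tfrac12\big((1-t)|x_0|+t|x_i|\big)\ge\tfrac12|x_i| .$$
So $1/(2B)\le s(y_{ij})\le2B$. Since $L\Lambda\le N$, all radii lie in $[1/M,M]$. Also $|x_i-x_0|\le2B\sqrt k\le M$.

There are at most $2M^3$ pairs $(i,j)$, and $e^{-\Lambda}=M^{-5}$. By Proposition 4.2, flatness fails for one of them with probability at most $1/M$. By (6), condition (A3) fails with probability at most $1/M+12mNB/M$. By the Gaussian tail bound, (A1) fails with probability at most $1/M$. Including the failure of Algorithm 1, the total is at most $5/M+0.12\,\delta\le\delta/2$. ∎

**Proof of Theorem 4.1.** Condition on the network and on $x_0$. Call a neuron *frequent* if its state at $x\sim\mathcal D$ differs from its state at $x_0$ with probability more than $\varepsilon/N$. Except with probability $Ne^{-m\varepsilon/N}\le\delta/2$, each frequent neuron shows such a difference at one of the samples. By Corollary 4.3, with probability at least $1-\delta$ the output is $f_U$ for a set $U$ containing all frequent neurons. The complement of $\Omega_U$ then has measure at most $\varepsilon$, and (2) completes the proof. ∎

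### 4.3 Discussion on tractability

Theorem 4.1 allows a small exceptional set. We now show that it can be removed in polynomial time for each fixed depth, but in general not when the depth grows.

**Theorem 4.4.** *Let $0<\delta\le1/100$, and assume that $\min(d,n_1,\dots,n_L)\ge C(L^3\log(N/\delta))^{14}$.*

*(i) There is an algorithm that uses $(N/\delta)^{CL^2}$ queries and operations and, with probability at least $1-\delta$, returns a network equal to $f$ on all of $\mathbb R^d$.*

*(ii) Assume also that $\sigma=0$, $L\ge C$ and $n_1,\dots,n_L\ge CdL^7\log N$. Any algorithm that makes at most $n_L^{cL^2}$ queries returns a function equal to $f$ with probability at most $1/10$, whatever its running time.*

For hidden layers of a common, sufficiently large width $n$, exact recovery in the setting of (ii) thus takes $n^{\Theta(L^2)}$ queries.

Both parts rest on the known fact that angles between inputs shrink like $1/\ell$ as they pass through the layers [15]. For standard Gaussians $Z,Z'$ with correlation $\rho=\cos\vartheta$, the formula of [9] states that
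$$2\,\mathbb E\,Z^+Z'^+=\Psi(\rho):=\rho+\frac{\sin\vartheta-\vartheta\cos\vartheta}{\pi}.$$

**Lemma 4.5.** *The function $\Psi$ is nondecreasing and $1$-Lipschitz. Its iterates satisfy*
$$1-\Psi^\ell(-1)\le C(\ell+1)^{-2},\qquad 1-\Psi^\ell(1/2)\ge c(\ell+1)^{-2}.$$

*Proof.* We have $\Psi'(\rho)=1-\vartheta/\pi\in[0,1]$, and $\Psi$ is convex with $\Psi(-1)=0$ and $\Psi(1)=1$. Put $t=1-\rho>0$ and $t'=1-\Psi(\rho)$. Then $t/2\le t'\le t$. The difference $t-t'=\pi^{-1}\int_0^\vartheta\alpha\sin\alpha\,d\alpha$ lies between $ct^{3/2}$ and $Ct^{3/2}$. So each iteration increases $t^{-1/2}$ by an amount between two positive constants. ∎

**Proof of Theorem 4.4.** We return to the original coordinates, so that $H_0(x)=x/\sqrt d$. Put $p_\ell(x)=(H_\ell(x),\sigma)$. In layer $\ell+1$ we can write $z_v(x)=\langle g_v,p_\ell(x)\rangle$, where $g_v$ now denotes a standard Gaussian vector with one more coordinate. Let $\rho_\ell(x,x')$ be the cosine of the angle between $p_\ell(x)$ and $p_\ell(x')$. Take $\eta=c_1L^{-3}$, with $c_1$ a small constant.

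For fixed $x,x'$, by (T1) and with conditional probability at least $1-2e^{-c\eta^2n_{\ell+1}}$,
$$\left|\frac{\langle H_{\ell+1}(x),H_{\ell+1}(x')\rangle}{|p_\ell(x)|\,|p_\ell(x')|}-\Psi(\rho_\ell(x,x'))\right|\le\eta. \tag{9}$$
Suppose that (9) holds in every layer for $(x,x')$, $(x,x)$ and $(x',x')$, and that $\sigma^2\le\eta\min(s(x),s(x'))^2$. Then $|p_\ell|^2\ge s^2/2$ at both points, so $|\rho_{\ell+1}-\Psi(\rho_\ell)|\le C\eta$. As $\Psi$ is $1$-Lipschitz,
$$|\rho_\ell-\Psi^\ell(\rho_0)|\le C\eta L=Cc_1L^{-2}. \tag{10}$$

(i) Let $m=\lceil(N/\delta)^{C_3L^2}\rceil$, with $C_3$ a large constant. Draw $x_1,\dots,x_m$ uniformly from the sphere of radius $\sqrt{d/\eta}$. By the assumption on $d$ and the widths, with probability at least $1-\delta/4$ all distinct pairs have $\rho_0\le1/2$ and all pairs satisfy (9) in all layers. By (10) and Lemma 4.5, all distinct pairs then have $\rho_\ell\le1-\gamma$ for every $\ell<L$, where $\gamma=c/L^2$.

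Fix a neuron $v$ and condition on lower layers that satisfy this bound. Slepian's inequality [21] says that, for a centered Gaussian vector with unit variances, the probability that all coordinates are nonpositive does not decrease when the correlations increase. We compare with the variables $\sqrt{1-\gamma}\,Z_0+\sqrt\gamma\,Z_i$, where the $Z_i$ are independent standard Gaussians. With $t^2=2\log(16N/\delta)$, this gives
$$\mathbb P\{z_v(x_i)\le0\text{ for all }i\}\le\mathbb P\{Z_0\le-t\}+\mathbb P\{Z_1\le t/\sqrt\gamma\}^m\le\frac{\delta}{16N}+\exp\big(-me^{-t^2/\gamma}\big).$$
For large $C_3$ the right side is at most $\delta/(8N)$. The same bound holds with the signs reversed. Hence
$$\mathbb P\{\text{every }z_v\text{ takes both signs on }x_1,\dots,x_m\}\ge1-\delta/2. \tag{11}$$
Apply Corollary 4.3 with $B=2/\sqrt\eta$. With probability at least $1-\delta$ the set $U$ contains all neurons, and then $f_U=f$.

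(ii) Fix $x_*\neq0$. Since $\sigma=0$, we identify $p_\ell$ with $H_\ell$. We first make (9) uniform in $x$. By (T4), $H_\ell(\mathbb R^d)$ lies in a union of at most $N^{dL}$ subspaces of dimension at most $d$. Given the first $\ell$ layers, take a $c\eta$-net of the unit sphere of each subspace. Together these nets have at most $e^{CdL\log N}$ points.

The map $p\mapsto\sqrt{2/n_{\ell+1}}\,(G_{\ell+1}p)^+$ is positively homogeneous. By (T2) it is $2$-Lipschitz on each of the subspaces, except with probability $e^{-cn_{\ell+1}}$ for each. Apply (T1), with $\eta/2$, at the points of the nets, and recall that $\eta^2n_{\ell+1}\ge CdL\log N$. With probability at least $0.99$, inequality (9) then holds in all layers for all pairs $(x,x)$ and $(x,x_*)$ with $x\neq0$. By (10) and Lemma 4.5,
$$\rho_{L-1}(x,x_*)\ge1-C/L^2\ge1/2\qquad\text{for all }x\neq0. \tag{12}$$

Let $\omega(x)=H_{L-1}(x)/|H_{L-1}(x)|$, and let $v$ be the neuron of layer $L$ that minimizes $\langle g_v,\omega(x_*)\rangle$. With probability at least $0.99$ this minimum is at most $-\sqrt{\log n_L}$. Condition on the coins of the algorithm and on all parameters except the output weight $o_v$ and the component $g_v^\perp$ of $g_v$ orthogonal to $\omega(x_*)$. The choice of $v$ does not involve these two, so they keep their distributions and remain independent.

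Run the algorithm on the network with $v$ deleted. Its queries and its output are now fixed. By (12), the component of $\omega(x)$ orthogonal to $\omega(x_*)$ has norm at most $C/L$. So $v$ is active at a given query $x\ne0$ with probability at most
$$\mathbb P\Big\{\langle g_v^\perp,\omega(x)\rangle>\tfrac12\sqrt{\log n_L}\Big\}\le n_L^{-2cL^2},$$
and it is inactive at $x=0$. With probability at least $0.99$, it is therefore inactive at all of the at most $n_L^{cL^2}$ queries. In that case the algorithm makes the same run on $f$, whatever the value of $o_v$.

By (11), with probability at least $0.99$ every neuron is active somewhere. Different values of $o_v$ then give different functions $f$. None of these four events depends on $o_v$, which has a density. On their intersection the output is thus correct with probability zero, and the overall success probability is at most $0.04$. ∎

## 5 Extensions and Limitations

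### 5.1 Other weights

The upper bounds use the output weights only through genericity. Almost surely, each $c(u,P)$ with $P$ meeting every layer is a nonzero linear form in $o$. Theorems 4.1 and 4.4(i) therefore remain true when the output layer is trained in any way and then perturbed by arbitrarily small independent Gaussian noise.

Theorem 3.1 applies to any hidden weights that satisfy (A1)–(A3). We do not know whether training the hidden layers preserves flatness. By the hardness results of Section 1.2, some assumption on these weights is necessary.

### 5.2 Precision and size

We have assumed exact function values and exact arithmetic, and we have not bounded the condition numbers of the systems (5). The results therefore say nothing about noisy queries. The algorithm recovers the function as a network with skip connections, and does not determine the signs of the original parameters.

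The exponents in the running time and in the width condition have not been optimized, and they are far too large for practical use. It remains open whether random networks are tractable when their depth is comparable to their width.
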